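\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Witt}{\mathfrak{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\KR}{\mathrm{KR}}
\newcommand{\HY}{\mathrm{HY}}
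\newcommand{\HH}{\mathrm{HH}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\SBim}{\mathrm{SBim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\title[Hamiltonians and Khovanov--Rozansky homology]{An action of polynomial Hamiltonians on Khovanov--Rozansky $\gl_N$-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The positive half of the Witt algebra consists of the Hamiltonians in $\C[x,y]$ that are linear in $y$. We extend its action on equivariant $\gl_N$-link homology to the whole Poisson algebra $\C[x,y]$, after deforming the homology over a space of plane curves. On the undeformed homologies, both equivariant and ordinary, this produces infinitely many operators that raise the cohomological degree. We show that they are nonzero on torus knots.
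\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Several link homologies carry actions of Lie algebras of vector fields. Khovanov and Rozansky made the positive half $\Witt$ of the Witt algebra act on triply graded homology \cite{KR16}. Qi, Robert, Sussan and Wagner defined the corresponding operators on foams \cite{QRSW24} and obtained an $\mathfrak{sl}_2$-action on the equivariant $\gl_N$-homology $\KR_N$ \cite{QRSW23}. Gu\'erin and Roz then proved that all of $\Witt$ acts on $\KR_N$, invariantly under isotopy \cite{GR25}. Later work treats colored links \cite{GR26} and, for $\mathfrak{sl}_2$, skein lasagna modules \cite{QRSWW}. Here we enlarge the Lie algebra.

Give $\C[x,y]$ the bracket $\{h,g\}=\partial_xh\,\partial_yg-\partial_yh\,\partial_xg$. Then $\Witt$ is the span of the elements $L_m=x^{m+1}y$, $m\ge-1$. The ground ring $\Lambda_N=\C[X_1,\dots,X_N]^{S_N}$ of $\KR_N$ parametrizes the polynomials $P_N=\prod_i(x-X_i)$, that is, the unions of $N$ vertical lines in the plane. The Witt algebra preserves this family. A general Hamiltonian bends the lines, so we consider the larger family of curves
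\[
f_N=x^N+\sum_{0\le a<N,\ b\ge0}t_{ab}\,x^ay^b
\qquad\text{over}\qquad \Lambda_N^\infty=\C[t_{ab}].
\]

\begin{thm}\label{thm:main}
For every $N\geq1$ there is a link homology $\HY_{f_N}(L)$ which is an isotopy invariant representation of the entire Lie algebra $\C[x,y]$. It is a module over $\Lambda_N^\infty$ and over a pair of variables $(x_c,y_c)$ for each component $c$ of $L$, and $h$ acts on each pair by its Hamiltonian vector field. The complex computing it specializes to the complex computing $\KR_N(L)$ when the $y_c$ and the $t_{ab}$ with $b\ge1$ are set to zero.
\end{thm}

This is a case of Theorem \ref{thm:general}, which attaches a link homology and a Lie superalgebra of symmetries to any family of plane curves. Two other cases concern the undeformed homologies. Put $\Omega=\Lambda_N[x]/(P_N,\partial_xP_N)$.

\begin{thm}\label{thm:equiv}
The homology $\KR_N(L)$ is an isotopy invariant representation of the Lie superalgebra $\Witt\ltimes y\Omega[y]$, where $gy^b$ acts by an odd $\Lambda_N$-linear operator of cohomological degree $2b+1$. The operators $L_m$ are those of \cite{GR25}, up to adding multiplications by polynomials. The action on the direct sum of the homologies of all torus knots is faithful.
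\end{thm}

\begin{thm}\label{thm:ord}
Ordinary $\gl_N$-homology is an isotopy invariant representation of the Lie algebra $xy\,\C[x,y]$, where $x^ay^b$ has cohomological degree $2b-2$. For $1\le a\le N-1$ and $b\ge2$, this operator is nonzero on the torus knot $T(b,-b-1)$.
\end{thm}

\begin{rmk}
We work over $\C$, whereas \cite{GR25} only inverts $2$. We do not treat colors or cobordism maps.
\end{rmk}

Hamiltonians were suggested by Gorsky and Mellit, who constructed such an action on the triply graded homology of $(n,n+1)$ torus knots and conjectured one for all links \cite{GM26}. The tautological operators of \cite{GHM24} are known to pass to $\gl_N$-homology \cite{CG24}; they lower the cohomological degree. The variables $y_c$ come from \cite{BS15,GH22,CLS20}. Differentials attached to the curves $x^my^k=0$ appear in the matrix factorization theory of Oblomkov and Rozansky \cite{OR22}, and the degrees of our odd operators match those of the negative differentials predicted in \cite{DGR06}.

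An action on triply graded homology would only reach the first pages of the spectral sequence to $\gl_N$-homology. We therefore act on the categories from which the complexes are built. The endomorphisms of the unit of a derived Drinfeld center carry a Poisson bracket and act as infinitesimal symmetries; for this principle see \cite{Toe13,BBBDN}. For Soergel bimodules, we compute these endomorphisms from the results of Gorsky, Hogancamp and Wedrich \cite{GHW22}.

\subsection{Outline}
Section \ref{sec:alg} introduces the Lie superalgebras and the deformation theory that we use. Section \ref{sec:soergel} applies it to Soergel bimodules. In Section \ref{sec:hom} we define the homologies and the action, and prove invariance. Section \ref{sec:witt} compares the action with that of \cite{GR25}, and Section \ref{sec:torus} proves the nonvanishing statements. Section \ref{sec:future} lists open questions.

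\section{Algebraic Background}\label{sec:alg}

\subsection{Conventions}
Degrees are cohomological, and Hom complexes are derived. The quantum grading is suppressed: morphisms of Soergel bimodules are taken in all quantum degrees. A complex is \emph{discrete} if its cohomology lies in degree $0$, and \emph{connective} if it lies in degrees $\le0$. Linear categories are presentable stable $\infty$-categories, and functors between them preserve colimits.

The ground ring $\Lambda$ is a polynomial $\C$-algebra on generators of even degrees $\le0$, finitely many in each degree. For a finite set $S$, let $\cO_S=\Lambda[x_i][[y_i]]_{i\in S}$ be the graded ring spanned by homogeneous series, where $|x_i|=0$ and $|y_i|=2$. If $\Lambda$ lies in degree $0$, this is a polynomial ring. We write $\cO_n$ when $S=\{1,\dots,n\}$, and $\cO=\cO_1$.

\subsection{The Lie superalgebra of a curve}
Let $\fa=(\Der\Lambda\ltimes\cO)\ltimes\cO$. The first copy of $\cO$ has the Poisson bracket, and the second is an abelian ideal on which $(\nu,h)$ acts by $\nu+\{h,-\}$. Let $\fa^+\subset\fa$ be given by $h\in y\cO$. Both act on $\cO$ by
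\begin{equation}\label{eq:act}
(\nu,h,\chi)\cdot g=\nu(g)+\{h,g\}-\chi g.
\end{equation}

\begin{dfn}
For $f\in\cO$ of degree $0$, the Lie superalgebra $\fg_f$ has
\[
\fg_f^{\ev}=\{D\in\fa: D\cdot f=0\},\qquad \fg_f^{\odd}=\cO/\fa\cdot f.
\]
Writing $d_g$ for the odd class of $g$, the remaining brackets are $[D,d_g]=d_{D\cdot g}$ and $[d_g,d_{g'}]=0$. A Hamiltonian $h$ has degree $|h|-2$ and $d_g$ has degree $|g|+1$. Replacing $\fa$ by $\fa^+$ defines $\fg_f^+$.
\end{dfn}

\begin{exa}\label{exa}
(1) Take $\Lambda_N^\infty$ with $|t_{ab}|=-2b$, and $f=f_N$. For $h\in\C[x,y]$, divide $\{h,f\}$ by the monic polynomial $f$. This shows that there is a unique pair $(\nu,\chi)$ with $(\nu,h,\chi)\cdot f=0$. By uniqueness, we get a homomorphism $\C[x,y]\to\fg_f$.

(2) Take $\Lambda_N$ and $f=P_N$. The odd part of $\fg_f^+$ is $y\Omega[y]$. The even part contains $\Witt$, with
\[
L_m=\Big(-\sum_iX_i^{m+1}\partial_{X_i},\ x^{m+1}y,\ -\sum_i\frac{x^{m+1}-X_i^{m+1}}{x-X_i}\Big).
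\]

(3) Take $\Lambda=\C$ and $f=x^N$. The even part of $\fg_f^+$ is $xy\,\C[x,y]$.
\end{exa}

\subsection{Infinitesimal symmetries}
We use the symmetric monoidal Morita $(\infty,2)$-category whose objects are monoidal $\Lambda$-linear categories and whose morphisms are bimodule categories \cite{Hau17}. Its product is written $\boxtimes$. A monoidal functor is regarded as a morphism.

For parallel morphisms $F,G\colon\cC\to\cD$, let $Z(F,G)$ be the linear category of bimodule functors between them. If $F$ and $G$ are monoidal functors, its objects consist of an \emph{underlying object} $M\in\cD$ and coherent isomorphisms $M\otimes F(-)\cong G(-)\otimes M$. Composing with another morphism gives \emph{whiskering} functors between these categories. Put $A(F)=\End_{Z(F,F)}(\one)$. For the identity of $\cC$ we write $Z(\cC)$ and $A(\cC)$; thus $Z(\cC)$ is the derived Drinfeld center.

\begin{dfn}\label{dfn:conf}
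A \emph{configuration} is built from the ring $\Lambda$ in finitely many steps. Each step adds one of the following items, to which we attach a complex $\fn$:
\begin{enumerate}
\item a monoidal category $\cC$, with $\fn=A(\cC)[2]$;
\item a morphism $F$ between $\boxtimes$-products of earlier categories, with $\fn=A(F)[1]$;
\item an object $M\in Z(F,G)$, where $F,G$ are formed from earlier morphisms and permutations of factors, with $\fn=\End(M)$;
\item a map $\varphi\colon M\to M'$ between earlier objects or units, with $\fn=\Hom(M,M')[-1]$.
\end{enumerate}
A construction is \emph{natural} if it is obtained from the items using composition, whiskering, $\boxtimes$, permutations, inverses, colimit-preserving adjoints with their units and counits, sums, cones, Hom complexes, and $\C$-linear combinations of maps.
\end{dfn}

\begin{prop}\label{prop:formal}
To each configuration $X$ one can attach a dg Lie algebra $\fg_X$ with the following properties.
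\begin{enumerate}
\item[(a)] For $X=\Lambda$ it is $\Der\Lambda$. A step from $X$ to $X'$ gives a fiber sequence $\fn\to\fg_{X'}\to\fg_X$ of dg Lie algebras.
\item[(b)] Natural complexes are representations of $\fg_X$, and natural linear or multilinear maps are equivariant. The adjoint action on $H^*\fn$ is the natural one.
\item[(c)] If the items of $X'$ are obtained naturally from $X$, there is a homomorphism $\fg_X\to\fg_{X'}$ compatible with these representations.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T$ be an augmented Artinian connective commutative dg algebra, with augmentation ideal $\mathfrak m$. Let $G_X(T)$ be the $\infty$-group of automorphisms of $X\otimes T$, semilinear over a $T$-algebra automorphism of $\Lambda\otimes T$ and trivialized modulo $\mathfrak m$. Extension of scalars replaces $Z(F,G)$ by the category of $T$-modules in it. Since $T$ has finite-dimensional cohomology, Hom complexes are tensored with $T$. All natural constructions therefore commute with this extension.

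The fiber of $G_{X'}(T)\to G_X(T)$ consists of the automorphisms of the new item alone. The double loop space of the automorphisms of $\cC$ is the space of units of $A(\cC)$, and the loop space of the automorphisms of $F$ is the space of units of $A(F)$. Hence, in all four cases, the double loop space of the fiber is the space associated with the complex $\fn[-2]\otimes\mathfrak m$. This is a formal moduli problem in $T$. The automorphisms of the free algebra $\Lambda$ also form one, with tangent complex $\Der\Lambda$. By induction, a sufficiently high loop space of $G_X$ is a formal moduli problem.

Thus $BG_X$ is $m$-proximate for some $m$, and the map to its universal formal moduli problem is an equivalence on $m$-fold loop spaces \cite[Section 5.1]{DAGX}. In characteristic zero, formal moduli problems are equivalent to dg Lie algebras, the underlying complex being the tangent complex of the loop group \cite[Theorem 2.0.2]{DAGX}. This defines $\fg_X$, and (a) can be read off on high loop spaces.

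Natural constructions are invariant under equivalences. So a natural complex $V$ gives homomorphisms $G_X(T)\to\operatorname{Aut}_T(V\otimes T)$ with which natural maps commute, and in (c) we get homomorphisms $G_X\to G_{X'}$. Now pass to Lie algebras. The description of the fiber above is itself invariant under equivalences, so it carries conjugation to the natural action.
\end{proof}

By construction, the connecting map in step (2) compares the automorphisms of the source and target of $F$ by whiskering. In step (4) it is $D\mapsto D\varphi$, up to sign.

\section{The Hamiltonian Action on Soergel Bimodules}\label{sec:soergel}

\subsection{One strand}
Let $\cC_1=\Mod\Lambda[x]$, $R=\Lambda[x_1,\dots,x_n]$ and $\cR=\cC_1^{\boxtimes n}=\Mod R$. The center $Z(\cC_1)$ is the category of modules over
\[
\Lambda[x]\otimes^L_{\Lambda[x,x']}\Lambda[x]=\Lambda[x,\theta],\qquad|\theta|=-1.
\]
Its unit is $O=\Lambda[x]$. The Koszul resolution gives $H^*A(\cC_1)=\cO$, with $y$ dual to $\theta$. Likewise $H^*A(\cR)=\cO_n$. Let $O'$ be a second copy of $O$, regarded as a separate item, and let $\eta\colon O\to O'$ be the identity map. Note that $\eta$ is not natural.

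\begin{lem}\label{lem:one}
After rescaling $y$ by a constant, the configuration $(\Lambda,\cC_1,O')$ has $H^*\fg=\fa$. The element $(\nu,h,\chi)$ acts on $H^*\End(O)$ by $\nu+\{h,-\}$, sends $\eta$ to $\chi\eta$, and acts on $H^*\Hom(O',O)$ by \eqref{eq:act}. Adding the unit functor $u\colon\Mod\Lambda\to\cC_1$ replaces $\fa$ by $\fa^+$.
\end{lem}

\begin{proof}
Both fiber sequences split: $\cC_1$ is defined over $\C$, and $O$ is a natural choice for $O'$. It remains to find the bracket on $H^*A(\cC_1)[2]$. By Proposition \ref{prop:formal}(b), $[h,-]$ is the natural action on the ring $\cO$, so it is a $\Lambda$-linear derivation. By antisymmetry the bracket is a biderivation. Derivations are $y$-adically continuous, so the bracket equals $c\{-,-\}$ with $c=[x,y]\in\C[x]$. The automorphism $x\mapsto x+\varepsilon$ gives a class $h$ with $[h,x]=1$. Hence $c$ is a nonzero constant, and we rescale $y$ to make it $1$.

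Finally $A(u)=\Lambda[x]$, and the connecting map is the surjection $h\mapsto h(x,0)$.
\end{proof}

Taking underlying objects is whiskering with $u^{\boxtimes n}$. It is therefore natural once $u$ is included.

\subsection{The center}
Let $\cC_n$ be the Ind-completion of the bounded homotopy category of the Soergel category $\SBim_n$, with scalars extended to $\Lambda$. The monoidal functor $\iota\colon\cR\to\cC_n$ is fully faithful, and its right adjoint $\Hom(\one,-)$ is an $\cR$-bimodule functor. For $w\in S_n$, acting on $\cR$, put
\[
\cZ_w=Z(w,\mathrm{id}_{\cR}),\qquad \cY_w=Z(\iota w,\iota).
\]
Whiskering $\iota\colon\cZ_w\to\cY_w$ is then fully faithful, so $A(\iota)=A(\cR)$. Its right adjoint $\pi$ is given on underlying objects by $\Hom(\one,-)$.

Let $\Res\colon Z(\cC_n)\to\cY_1\to Z(\cR)$ be whiskering followed by $\pi$, and let $\Ind$ be its left adjoint. Let $I$ denote the left adjoint of the forgetful functor of either center, so that $\Ind I(\one)=I(\one)$.

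Since $\SBim_n$ is pivotal, the center of $\cC_n$ is equivalent to its trace, and $I$ corresponds to the trace functor \cite{BZN}; see also \cite[Section 2.7]{HL}. For Soergel bimodules $B,B'$, the complex $\Hom(IB,IB')$ is thus a cyclic bar complex. It is connective, and its $H^0$ is the space of morphisms in the ordinary horizontal trace $\Tr_0$. In these terms we have the following.

\begin{thm}[{\cite[Theorems 1.3 and 1.8]{GHW22}}]\label{thm:GHW}
Let $\Lambda=\C$. The object $I(\one)$ is a compact generator of $Z(\cC_n)$, and $\cE=\End I(\one)$ has cohomology $R[\theta_1,\dots,\theta_n]\rtimes S_n$. The corresponding algebra for $\cR$ has cohomology $R[\theta_1,\dots,\theta_n]$, and $\Ind$ induces the inclusion.
\end{thm}

So $Z\mapsto\Hom_{\cC_n}(\one,Z)$ identifies $Z(\cC_n)$ with $\cE$-modules, and $\Res$ and $\Ind$ become restriction and extension of scalars. Discrete $\cE$-modules are $R\rtimes S_n$-modules. The unit corresponds to $R$, and we fix the signs of the generators $s_i$ so that they act on it by permutations.

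\begin{prop}\label{prop:center}
\begin{enumerate}
\item[(a)] Whiskering identifies $H^*A(\cC_n)$ with $\cO_n^{S_n}\subset\cO_n=H^*A(\iota)$. Similarly, $H^*A(\cC_n\boxtimes\cC_1)=\cO_{n+1}^{S_n}$.
\item[(b)] For $B\in\SBim_n$, the object $I(B)$ is a summand of a finite sum of copies of $I(\one)$.
\end{enumerate}
\end{prop}

\begin{proof}
First let $\Lambda=\C$. The map in (a) is the restriction from $\End_\cE(R)$ to $\End_{R[\theta]}(R)$. On the second pages of the Ext spectral sequences it is
\[
\operatorname{Ext}_{R[\theta]\rtimes S_n}(R,R)=R[y]^{S_n}\hookrightarrow R[y]=\operatorname{Ext}_{R[\theta]}(R,R).
\]
Both pages lie in even total degree, with one term in each, so the sequences degenerate. The same argument applies to $\cE\otimes\C[x_{n+1},\theta_{n+1}]$. The module $R$ has a free resolution with finitely many generators in each degree, so the result for general $\Lambda$ follows by completed extension of scalars.

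In (b), $I(B)$ is a perfect module over the connective algebra $\cE$. Both it and its dual $\Hom(IB,I\one)$ are connective. Hence it is finitely generated projective.
\end{proof}

\subsection{Rouquier complexes}
Let $R_w$ be the quotient of $R\otimes_\Lambda R$ that defines the graph of $w$. Then $\cZ_w$ and $\cY_w$ are the categories of $R_w$-modules in the $R\otimes_\Lambda R$-linear categories $\cR$ and $\cC_n$ \cite[Section 4.8.4]{HA}. Replace $R_w$ by its Koszul resolution. A module is then a complex with anticommuting dot-sliding homotopies $\xi_1,\dots,\xi_n$, and in a tensor product the homotopies along each strand add.

We use the same letter for a braid and its Rouquier complex, with $\sigma_i=[B_i\to\one]$ and $\sigma_i^{-1}=[\one\to B_i]$. In both, $\one$ has degree $0$.

\begin{lem}\label{lem:rouq}
Over $\C$, a braid $\beta$ with permutation $w$ has a unique lift to $\cY_w$. For any $\Lambda$, this lift has $H^*\End_{\cY_w}(\beta)=\cO_n$.
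\end{lem}

\begin{proof}
A lift is a map of $R\otimes R$-algebras $R_w\to\End_{\cC_n}(\beta)$. Since $\beta$ is invertible and slides dots according to $w$, the target is discrete and equal to $R_w$. So the space of lifts is contractible. The lift is an invertible $2$-morphism, so its endomorphisms are $A(\iota)$.
\end{proof}

Let $C$ be the set of cycles of $w$, that is, of components of the closure of $\beta$. The Koszul algebra that describes $\cZ_w$ is quasi-isomorphic to $\Lambda[x_c,\theta_c]_{c\in C}$, where $\theta_c=\sum_{i\in c}\xi_i$. Let $O_w\in\cZ_w$ be the module $\Lambda[x_c]$. Then $H^*\End(O_w)=\cO_C$ and, up to the rescaling of $y$,
\begin{equation}\label{eq:yify}
\Hom(O_w,M)=\Big(M[[y_c]],\ d+\sum_c y_c\theta_c\Big).
\end{equation}
The ring $\cO_n$ acts on $O_w$ through $(x_i,y_i)\mapsto(x_c,y_c)$ for $i\in c$.

\section{Equivariant Link Homology}\label{sec:hom}

\subsection{Definition of the homology}
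Fix $f\in\cO$ of degree $0$ and view it as a map $\varphi\colon O'\to O$. Put
\[
K=\operatorname{Cone}(\varphi),\qquad \widetilde Z=\Ind(K^{\boxtimes n})\in Z(\cC_n).
\]
The filtration $O\to K$ induces a finite filtration of $\widetilde Z$. Its associated graded is the object $\widetilde Z$ for $f=0$.

The invertible object $\sigma_i\in\cY_{s_i}$ is an isomorphism $\iota s_i\cong\iota$, so it gives a natural isomorphism $\Ind\circ s_i\cong\Ind$. On $I(\one)$ this is a unit of $R\rtimes S_n$, defined over $\C$, which conjugates $R$ by $s_i$. Such a unit is a scalar multiple of $s_i$, and we rescale it to be $s_i$. Composing with the symmetry of $K^{\boxtimes n}$ gives a natural filtered endomorphism $u_i$ of $\widetilde Z$. Choose a reduced word for each $w\in S_n$, let $u_w$ be the corresponding product, and put $e=\frac1{n!}\sum_wu_w$.

Suppose that $K$ is a discrete module $V$, or that $f=0$ and $V=O\oplus O'[1]$. Then
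\begin{equation}\label{eq:ind}
\widetilde Z=(R\rtimes S_n)\otimes_RV^{\otimes n},\qquad u_i(a\otimes v)=as_i\otimes s_iv.
\end{equation}
In these cases $e$ is a projector, with image the permutation module $V^{\otimes n}$.

For general $f$, it follows that $e^2-e$ vanishes on the associated graded, and so is nilpotent. Hence a polynomial in $e$ is a projector that agrees with $e$ on the associated graded. Let $Z_f$ be its image. It has a finite filtration with associated graded $Z_0$, and its construction commutes with change of $\Lambda$. The projector is natural, so Proposition \ref{prop:formal}(b) applies to the cohomology of complexes built from $Z_f$.

\begin{dfn}
For a braid $\beta$, put $M_f(\beta)=\pi(Z_f\otimes\beta)\in\cZ_w$ and
\[
H_f(\beta)=H^*M_f(\beta),\qquad \HY_f(\beta)=H^*\Hom(O_w,M_f(\beta)).
\]
\end{dfn}

If $\Lambda$ lies in degree $0$ and $P\in\Lambda[x]$ is monic of degree $N$, let $\cF_P$ be the functor on $\SBim_n$ that takes a web to the $\gl_N$ state space of its closure, with Frobenius algebra $\Lambda[x]/(P)$.

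\begin{prop}\label{prop:ident}
The complex $M_P(\beta)$ is $\cF_P(\beta)$, and $M_0(\beta)$ is $\bigoplus_k\HH^k(R,\beta)[k]$, with Hochschild cohomology taken termwise. The homotopies $\xi_i$ correspond. Thus $H_P$ is $\gl_N$-homology, $H_0$ is triply graded homology, and $\HY_P$, $\HY_0$ are their $y$-ifications.
\end{prop}

\begin{proof}
We use annular evaluation \cite{QRS18,GW23}: the functors $\cF_P$ and $\HH^*$ factor through $\Tr_0$, and their values at $\one$ are the permutation modules $V^{\otimes n}$ over $R\rtimes S_n$, where $V$ is the value on one strand. For $P$ with coefficients in $\Lambda$, the assertion about the $S_n$-action can be checked at closed points.

For $B\in\SBim_n$ we have $\Hom(\one,Z_f\otimes B)=\Hom(I(B^\vee),Z_f)$. By Proposition \ref{prop:center}(b) and \eqref{eq:ind}, this is discrete when $f=P$, and is a sum of shifts of functors with discrete values when $f=0$. It factors through $\Tr_0$ and has value $V^{\otimes n}$ at $\one$. By the same proposition, an additive functor on $\Tr_0$ is determined by this module. This identifies the functors on $\SBim_n$. An $\cR$-bimodule functor on $\cC_n$ with discrete values on $\SBim_n$ is determined by that restriction. The last assertion follows from \eqref{eq:yify}.
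\end{proof}

\subsection{The action}
We treat $\HY_f$ and $H_f$ together. For $\HY_f$ put $Q=\cO_C$. For $H_f$ put $Q=\Lambda[x_c]$, include $u$ in every configuration, and read $\fa^+$, $\fg_f^+$ for $\fa$, $\fg_f$. Define
\[
X^0=(\Lambda,\cC_1,O';\ \cC_n,\iota;\ \sigma_1,\dots,\sigma_{n-1},\beta,O_w),\qquad X(\beta)=(X^0,\varphi).
\]
Then $H^*\fg_{X(\beta)}$ acts on the homology. Let $U(\beta)$ be the homology obtained by replacing $K$ with $O\oplus O[1]$. It is the triply graded homology with scalars extended to $Q$, and $H^*\fg_{X^0}$ acts on it.

\begin{prop}\label{prop:lift}
The map $H^{\ev}\fg_{X(\beta)}\to\fa$ has image $\fg_f^{\ev}$. An element of its kernel acts on the homology and on $U(\beta)$ as multiplication by one and the same element of $Q$, and every element of $Q$ occurs. Moreover $\fg_f^{\odd}$ embeds in $H^{\odd}\fg_{X(\beta)}$, with the brackets of $\fg_f$.
\end{prop}

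\begin{proof}
Start from Lemma \ref{lem:one} and add $\cC_n$ and $\iota$. The relative term is the fiber of $A(\cC_n)[2]\to A(\iota)[2]$. By Proposition \ref{prop:center}(a), its cohomology is $\cO_n/\cO_n^{S_n}$, placed in odd degrees. The connecting map kills $\Der\Lambda$ because $\iota$ is defined over $\C$, and it kills $\chi$. The automorphism $1+\varepsilon h$ of $O$ induces $1+\varepsilon\sum_ih(x_i,y_i)$ on $O^{\boxtimes n}$. This is symmetric, so the connecting map kills $h$ too. The even cohomology is therefore still $\fa$.

Next add the objects. Their endomorphism complexes have even cohomology, by Lemma \ref{lem:rouq} and \eqref{eq:yify}. So $H^{\ev}\fg_{X^0}\to\fa$ is surjective, and its kernel comes from these endomorphisms. Those of the $\sigma_i$ act by zero, since $\pi(\widetilde Z\otimes\beta)$ is defined without them. Those of $\beta$ and $O_w$ act, up to sign, through $\cO_n\to Q$ and $\cO_C$, except that $O_w$ plays no role for $H_f$.

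Finally, adding $\varphi$ gives an exact sequence
\[
0\to H^{\ev}\fg_{X(\beta)}\to H^{\ev}\fg_{X^0}\xrightarrow{D\mapsto D\cdot f}\cO\to H^{\odd}\fg_{X(\beta)}.
\]
The last map comes from the ideal $\Hom(O',O)[-1]$. The adjoint action on this ideal is \eqref{eq:act}. Its cohomology is odd, so the bracket of two of its classes is zero.
\end{proof}

A lift of $(\nu,h,\chi)$ satisfies the Leibniz rule with respect to the derivation $\nu+\sum_c\{h(x_c,y_c),-\}$ of $Q$. We remove the ambiguity in the lift by a determinant.

\begin{lem}
Over $\Lambda=\C$, the $Q$-module $U(\beta)$ is finitely generated, of rank $r>0$.
\end{lem}

\begin{proof}
Triply graded homology is finitely generated over $\C[x_c]$. Its Euler characteristic is the unreduced HOMFLY-PT series, which has a pole of order $|C|$ at $q=1$ \cite{LM87}. So the alternating sum of ranks is nonzero in some Hochschild degree. The spectral sequence from $H_0(\beta)[y_c]$ to $\HY_0(\beta)$ preserves finite generation and this alternating sum.
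\end{proof}

Over $\C$, the module $\Hom_Q(\bigwedge^rU(\beta),Q)$ is reflexive of rank one over a polynomial ring. It is therefore free, on a generator $\delta$ that is unique up to $\C^\times$. By flat base change, $\delta$ is also a free generator for general $\Lambda$.

Call a lift $\widetilde D$ of $D\in\fg_f^{\ev}$ \emph{normalized} if $\widetilde D\delta=0$. Adding multiplication by $p$ changes $\widetilde D\delta$ by $-rp\delta$. Hence normalized lifts exist, and they all act in the same way. The bracket of two normalized lifts is normalized.

Let component $c$ have $n_c$ strands and self-writhe $\mathrm{wr}_c$. For $D=(\nu,h,\chi)$ with normalized lift $\widetilde D$, put
\begin{equation}\label{eq:rho}
\rho(D)=\widetilde D-\sum_{c\in C}\frac{n_c-\mathrm{wr}_c-1}{2}\,\chi_c,
\end{equation}
where $\chi_c$ is the image of $\chi(x_c,y_c)$ in $Q$. The map $D\mapsto\chi_c$ is a $1$-cocycle, and the operators $d_g$ are $Q$-linear. So $\rho$ and the $d_g$ define a representation.

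\begin{thm}\label{thm:general}
For every $\Lambda$ and $f$, the representations $\HY_f(\beta)$ of $\fg_f$ and $H_f(\beta)$ of $\fg_f^+$ depend, up to $Q$-linear isomorphism, only on the oriented link obtained by closing $\beta$.
\end{thm}

Lemma \ref{lem:rouq} gives invariance under braid relations. It remains to check the two Markov moves.

\subsection{Markov I}
Add a braid $\gamma$ with permutation $v$ to the configuration. As in Proposition \ref{prop:lift}, every element of $\fg_f^{\ev}$ still lifts. Conjugation by $\gamma$ is an equivalence $\cY_w\to\cY_{vwv^{-1}}$. It commutes with tensoring by central objects, and it restricts on $\cZ_w$ to relabeling by $v$. Hence it intertwines the right adjoints $\pi$, which gives a natural isomorphism
\[
M_f(\gamma\beta\gamma^{-1})\cong v\cdot M_f(\beta).
\]
We may take $v\cdot O_w$ for $O_{vwv^{-1}}$. By Proposition \ref{prop:formal}(c), the resulting isomorphism of homologies commutes with all lifts and with the $d_g$. The same holds for $U$, so normalized lifts correspond. The correction in \eqref{eq:rho} is unchanged.

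\subsection{Markov II}
Let $\beta$ have $n$ strands, and put $\sigma=\sigma_n$ and $s=s_n$. Add to the configuration the category $\cC_{n+1}$, the inclusion $j\colon\cC_n\boxtimes\cC_1\to\cC_{n+1}$, and the braid generators on $n+1$ strands. We take $j\circ(\iota\boxtimes\mathrm{id})$ as the new $\iota$. Since $j$ is fully faithful, Proposition \ref{prop:center}(a) identifies $H^*A(\cC_{n+1})\to H^*A(j)$ with the inclusion $\cO_{n+1}^{S_{n+1}}\subset\cO_{n+1}^{S_n}$. The proof of Proposition \ref{prop:lift} then shows that every element of $\fg_f^{\ev}$ lifts.

\smallskip\noindent\emph{Step 1: adding a strand.}
Induction to $\cC_{n+1}$ can be done in two stages, through $\cC_n\boxtimes\cC_1$. The unit of the second adjunction gives a natural map $j(\widetilde Z\boxtimes K)\to\widetilde Z$ in $Z(j,j)$. Composing with the projectors, we obtain
\begin{equation}\label{eq:kun}
M_f(\beta)\boxtimes K\to M_f(\beta\boxtimes\one).
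\end{equation}
For $f=0$ this comes from a transformation of functors on $\Tr_0$. By \eqref{eq:ind}, its value at $\one$ is the identity of $V^{\otimes(n+1)}$. So it is the usual K\"unneth isomorphism for $\HH^*$. For general $f$, the map \eqref{eq:kun} is an isomorphism on the associated graded, hence an isomorphism.

\smallskip\noindent\emph{Step 2: joining it to a component.}
Let $\tau=\pi(\sigma)\in\cZ_s$. Its underlying complex is $[R\to R]$ with differential $x_n-x_{n+1}$, up to sign. So $\tau$ is the discrete module $R/(x_n-x_{n+1})$. The counit $\iota\tau\to\sigma$ is the zip in degree $-1$ and the identity in degree $0$. Together with Lemma \ref{lem:rouq}, this gives a cofiber sequence
\begin{equation}\label{eq:skein}
\sigma^{-1}[1]\to\iota\tau\to\sigma .
\end{equation}
Define $S\colon\cZ_w\to\cZ_{ws}$ by $S(M)=(M\boxtimes O)\otimes\tau$. This adjoins $x_{n+1}$ and then sets it equal to $x_n$. The homotopies on $O$ and $\tau$ vanish, so $S$ does not change the underlying $\Lambda[x_c,\theta_c]$-module. Thus $S$ is a natural equivalence, and we may take $S(O_w)$ for $O_{ws}$. Using \eqref{eq:skein} to define $\sigma^{-1}$, we obtain both $X(\beta\sigma)$ and $X(\beta\sigma^{-1})$ naturally from our configuration.

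\smallskip\noindent\emph{Step 3: the isomorphisms.}
Write $M=M_f(\beta)$. By \eqref{eq:kun}, the object $E=(M\boxtimes K)\otimes\tau$ is the middle term of two cofiber sequences:
\begin{gather*}
S(M)\to E\to(M\boxtimes O')\otimes\tau\,[1],\\
M_f(\beta\sigma^{-1})[1]\to E\to M_f(\beta\sigma).
\end{gather*}
For $f=0$, the composite $S(M)\to M_f(\beta\sigma)$ sends $v$ to $v\otimes1$ in the oriented resolution. This is the standard Markov quasi-isomorphism of triply graded homology \cite{Kho07,GH22}. By the filtration, the composite is an isomorphism for every $f$.

It follows that $S(M)\oplus M_f(\beta\sigma^{-1})[1]\to E$ is an isomorphism. So the other composite $M_f(\beta\sigma^{-1})\to(M\boxtimes O')\otimes\tau$ is one as well. Identifying $O'$ with $O$ by $\eta$, we get isomorphisms $\mu_\pm$ from the homology of $\beta$ to that of $\beta\sigma^{\pm1}$.

\smallskip\noindent\emph{Step 4: equivariance.}
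Only two ingredients of $\mu_\pm$ are not natural. One is $\eta$, which occurs in $\mu_-$. The other occurs only for $H_f$: the underlying complexes of $M$ and $S(M)$ are identified by means of the generator of the cyclic module $H^*\tau$. A lift $\widetilde D$ multiplies this generator by some polynomial $p$, and multiplies $\eta$ by $\chi$. If $c$ is the stabilized component, then
\[
\widetilde D\mu_+=\mu_+(\widetilde D+p),\qquad
\widetilde D\mu_-=\mu_-(\widetilde D+p+\chi_c),
\]
with $p=0$ for $\HY_f$.

On $U$ the same formulas hold with the same $p$ and without $\chi_c$, because $U$ does not involve $O'$. There the isomorphisms are defined over $\C$, so they preserve $\delta$ up to a scalar. Normalizing the lifts therefore removes $p$. The coefficient of $\chi_c$ in \eqref{eq:rho} is unchanged by a positive stabilization and increases by one under a negative stabilization. This removes $\chi_c$. The classes $d_g$ act trivially on everything built without $\varphi$, so they commute with $\mu_\pm$. This proves Theorem \ref{thm:general}. \qed

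\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:general} to Example \ref{exa}(1). The statement about specialization follows from \eqref{eq:yify}, base change for $Z_f$, and Proposition \ref{prop:ident}.
\end{proof}

In the same way, Examples \ref{exa}(2) and (3) give the actions in Theorems \ref{thm:equiv} and \ref{thm:ord}. The next two sections prove their remaining assertions.

\section{Comparison with the Witt Action}\label{sec:witt}

\begin{prop}
On $\KR_N(\beta)=H_{P_N}(\beta)$, the operator $L_m$ of \cite{GR25} differs from $\rho(L_m)$ by multiplication by an element of $\Lambda_N[x_c]$. In particular, the two operators have the same brackets with the $d_g$.
\end{prop}

\begin{proof}
Morphisms of Soergel bimodules are represented by foams built from zips, unzips, digons, associators and dots. The formulas of \cite{QRSW24,GR25} for these foams do not involve $N$. They define a monoidal derivation $\partial$ of $\SBim_n$ with $\partial x_i=-x_i^{m+1}$. On state spaces, the foam operator satisfies
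\begin{equation}\label{eq:leib}
L_m(\psi v)=(\partial\psi)v+\psi(L_mv)
\end{equation}
for every morphism $\psi$ of $\SBim_n$. The red dots that \cite{GR25} places at the crossings amount to an isomorphism between $\beta$ and its image under $1+\varepsilon\partial$.

Combine these with the actions on $\Lambda_N$ and $O'$ from Example \ref{exa}(2). By the uniqueness in Lemma \ref{lem:rouq}, which also holds over the dual numbers, we obtain an automorphism of $X(\beta)$ over $\C[\varepsilon]/(\varepsilon^2)$. Its class is a lift of $L_m$. It acts on each $\cF_{P_N}(B)$ by an operator that also satisfies \eqref{eq:leib}, and on the complex of $\beta$ by adding the same red dots.

The difference of the two operators is $\Lambda_N$-linear and commutes with every $\psi$. Now $Z_{P_N}$ is a quotient of the unit as a discrete $\cE$-module. By Proposition \ref{prop:center}(b), $\cF_{P_N}(B)$ is therefore spanned by the elements $\psi(1)$ with $\psi\in\Hom(\one,B)$. So the difference is multiplication by its value on $1\in\cF_{P_N}(\one)$, which is a polynomial. Changing the lift also adds a polynomial.
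\end{proof}

\section{Torus Knots}\label{sec:torus}

Let $n\ge2$, let $\FT$ be the full twist on $n$ strands, and put $\beta=\FT\,\sigma_1\cdots\sigma_{n-1}$. The closure of $\beta^{-1}$ is $T(n,-n-1)$. For monic $P$, put $V=\Lambda[x]/(P)$ and $\omega(x,x')=(P(x)-P(x'))/(x-x')$. The zip $\cF_P(\one)\to\cF_P(B_i)$ is the quotient of $V^{\otimes n}$ by $\omega(x_i,x_{i+1})$. Hence
\[
v=\prod_{i<n}\omega(x_i,x_{i+1})\in H^0_P(\beta^{-1})\subset V^{\otimes n}.
\]
All the $x_i$ act in the same way on $v$, and $v$ generates a free $V$-module of rank one.

\subsection{Even operators}
We use a theorem of Gorsky and Hogancamp \cite{GH22}. Over $\C$, the module $H^*\Hom_{\cY_1}(\one,\FT)$ is isomorphic to the ideal $J\subset\cO_n$ generated by alternating polynomials. It is free over $\C[y_1,\dots,y_n]$, so $H^*\Hom_{\cC_n}(\one,\FT)=J/(y)J$. Cohomological degree $0$ corresponds to degree $\binom n2$ in the $y_i$.

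\begin{lem}\label{lem:even}
Let $\Lambda=\C$, and let $D\in\fg_P^+$ have Hamiltonian $r(x)y^n$ with $r\notin(P)$. There is a class $z'\in H^{2-2n}\Hom_{\cC_n}(\one,\beta)$ such that $z'\cdot Dv\neq0$ in $H_P(\one)=V^{\otimes n}$.
\end{lem}

\begin{proof}
Since $D$ has positive degree, all its lifts act in the same way on $H_P$. Let $z\in J$ be the determinant whose $i$th row is $(1,y_i,\dots,y_i^{n-2},x_i)$. Define $\lambda\colon J\to\C[x]$ by setting all $x_i$ equal to $x$, dividing by $\prod_{i<j}(y_j-y_i)$, and setting all $y_i$ to zero. This map is surjective and kills $(y)J$. It therefore gives an isomorphism from
\[
H^0\Hom_{\cC_n}(\one,\FT)=R/(x_i-x_j)
\]
to $\C[x]$. The source is generated by the inclusion $\one\to\FT$.

By the Leibniz rule, a lift of $D$ acts on $J$ as $\sum_i\{r(x_i)y_i^n,-\}$ plus an $\cO_n$-linear endomorphism. The latter is multiplication by a polynomial. Differentiate $z$ column by column. Every term that keeps both the first and the last column vanishes when the $x_i$ are equal. Since $\{ry^n,x\}=-nry^{n-1}$, we get $\lambda(Dz)=-nr$.

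Let $z'$ be the product of $z$ with the inclusion $\one\to\sigma_1\cdots\sigma_{n-1}$. That inclusion is killed by $D$ for degree reasons. So $Dz'$ is a nonzero scalar multiple of $r$ times the inclusion $\one\to\beta$. The product $z'\cdot v$ vanishes, because it has negative degree. Hence $z'\cdot Dv=-(Dz')\cdot v$, which is a nonzero multiple of $rv\ne0$.
\end{proof}

Taking $P=x^N$ and $r=x^a$ completes the proof of Theorem \ref{thm:ord}.

\subsection{Odd operators}

\begin{prop}\label{prop:odd}
If $0\ne g\in\Omega$, then $d_{gy^{n-1}}v\neq0$ in $\KR_N(\beta^{-1})$.
\end{prop}

\begin{proof}
Here $N\ge2$, and $\Omega$ is the coordinate ring of the affine space of pairs $(P,c)$ in which $c$ is a multiple root of $P$. So $g$ is nonzero at some pair with $P=(x-c)^2G$, where $G$ has simple roots different from $c$. Both $v$ and $d_{gy^{n-1}}$ are compatible with base change. It therefore suffices to work over $\Lambda=\C[t]$ with
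\[
P_t=((x-c)^2-t)\,G.
\]
Put $r=(x-c)G$. Then
\begin{equation}\label{eq:bock}
\{ry^n,P_t\}\equiv-2nt\,G^2y^{n-1}\pmod{P_t}.
\end{equation}
So $ry^n$ defines an element $D\in\fg^+_{P_0}$, to which Lemma \ref{lem:even} applies.

Let $\mathfrak l$ be the fiber of $\fg_{X(\beta^{-1})}\to\Der\Lambda$. It governs the $\Lambda$-linear automorphisms, which can be tested on square-zero extensions of $\Lambda$ by $\Lambda$-modules. Thus $\mathfrak l$ and its action are $\Lambda$-linear, and they reduce modulo $t$ to those for $P_0$. Let $\mathsf b$ be the connecting homomorphism of $0\to\Lambda\xrightarrow{t}\Lambda\to\C\to0$, and let $\bar v$ be the reduction of $v$. Then $\mathsf b(D\bar v)=\mathsf b(D)v$. The last step in the construction of $\mathfrak l$ takes the fiber of the map $D\mapsto D\cdot P_t$. So \eqref{eq:bock} gives $\mathsf b(D)=\pm2n\,d_{G^2y^{n-1}}$.

Suppose that $\mathsf b(D\bar v)=0$. Then $D\bar v$ lifts to a class $v'\in H_{P_t}^{2n-2}(\beta^{-1})$. For a polynomial with distinct roots, the homology of a knot lies in degree $0$ \cite{Gor04,RW16}. So $v'$ is torsion over $\C[t]$. Since $V^{\otimes n}$ is free, $z'\cdot v'=0$. Reducing modulo $t$ contradicts Lemma \ref{lem:even}.

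Thus $d_{G^2y^{n-1}}v$ is nonzero, and it is killed by $t$. After localizing at $t=0$, the ring $\Lambda[x]/(P_t,\partial_xP_t)$ is $\C$, by evaluation at $(t,x)=(0,c)$. Both $g$ and $G^2$ are nonzero there, so $d_{gy^{n-1}}v\ne0$.
\end{proof}

The kernel of the action in Theorem \ref{thm:equiv} is graded. Its odd part is zero by Proposition \ref{prop:odd}. Its even part is zero because $\Witt$ acts faithfully on $\Lambda_N$, and $v$ generates a free $\Lambda_N$-module. This completes the proof of Theorem \ref{thm:equiv}.

\begin{exa}
For every $N\ge2$, the operator $d_y$ is nonzero on the equivariant homology of a trefoil. It maps the free part, in degree $0$, to the torsion part, in degree $3$.
\end{exa}

\section{Future Directions}\label{sec:future}

\subsection{Cobordisms}
We expect the operators of positive degree on $H_P$ to commute with all cobordism maps. Some band maps do not come from morphisms of Soergel complexes, so this needs an argument beyond Section \ref{sec:hom}.

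\subsection{Explicit formulas}
Our operators are defined by deformation theory. It would be useful to describe them by foams, and to compare the Hamiltonians $x^k$ with the tautological operators of \cite{GHM24}. Such formulas might also give a version in positive characteristic, where the projector $e$ is not available.

\end{document}
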